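# The frame set of a monotone window

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the Gabor frame set of every non-increasing window supported on a half-line. More generally, we treat every bounded integrable window that is non-increasing on each side of the origin. The obstructions to the frame property form an explicit arithmetic list. In particular, the theorem of Belov and Kulikov on stably decreasing windows holds for all bounded integrable strictly decreasing windows, and we characterize the one-sided monotone windows whose frame set is $\{\alpha\beta\le1\}$.

## 1. Introduction and results

The frame set $\mathcal F(g)$ of $g\in L^2(\mathbb R)$ is the set of $(\alpha,\beta)\in(0,\infty)^2$ for which
$$\mathcal G(g;\alpha,\beta)=\{e^{2\pi i\beta my}g(y-\alpha n)\}_{m,n\in\mathbb Z}$$
is a frame for $L^2(\mathbb R)$. Always $\mathcal F(g)\subset\{\alpha\beta\le1\}$ [G, Corollary 7.5.1].

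### Previous results

To my knowledge, the best results on monotone windows are the following.

* Janssen [J] proved that integrable windows supported and strictly decreasing on $[0,\infty)$ generate frames when $1/(\alpha\beta)$ is an integer.
* Belov and Kulikov [BK] considered *stably decreasing* windows $g\ge0$ on $[0,\infty)$. These satisfy $g(y+t)\le q(t)g(y)$ for $y\ge0$, with $q(t)<1$ for each $t>0$. They proved that $\mathcal F(g)=\{\alpha\beta\le1,\ g(\alpha-)>0\}$. Their hypothesis forces exponential decay and excludes flat pieces. Their theorem contains the Herglotz theorem of [BKL].
* Dai and Sun [DS] determined the frame set of the indicator of an interval. Dai and Zhu [DZ] determined that of the Haar function.

The frame set problem was recently solved for continuous integrable totally positive functions [DGLST] and for the first Hermite function [FP]. Those results do not apply here, since all our windows have a jump.

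### The main theorem

Let $\mathcal D$ be the class of nonzero real $g\in L^1\cap L^\infty$ that are non-increasing on $(-\infty,0)$ and on $(0,\infty)$. Such a function is $\le0$ on the left and $\ge0$ on the right. We call $g$ *one-sided* if it vanishes on $(-\infty,0)$.

We take $g$ right-continuous and normalize $g(0)-g(0-)=1$. The restriction $\mu$ of $-dg$ to $\mathbb R\setminus\{0\}$ is then a probability measure, and
$$g(y)=\int\big(\mathbf 1[y\ge0]-\mathbf 1[y\ge c]\big)\,d\mu(c),\qquad \int|c|\,d\mu=\|g\|_1,\qquad\int c\,d\mu=\int g. \tag{1}$$

Assume $\alpha\beta\le1$ and put
$$a=\alpha,\qquad b=1/\beta,\qquad \delta=b-a\ge0 .$$
If $\alpha\beta=p/q$ in lowest terms, put $w=a/p=b/q$. If $\alpha\beta$ is irrational, put $w=0$.

For $r>0$, an *$r$-interval* is a half-open interval, of either type, that has length $r$ and contains $0$. The only $0$-interval is $\{0\}$. The sawtooth function is $((y))=y-\lfloor y\rfloor-\frac12$ for $y\notin\mathbb Z$, and $((y))=0$ for $y\in\mathbb Z$.

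**Definition.** Let $h\ge0$ and $M\ge1$ be integers with $A:=a-h\delta>0$. Put $\gamma=M\delta/A$, let $L\in\mathbb N\cup\{\infty\}$ be the order of $\gamma$ in $\mathbb R/\mathbb Z$, and suppose $h<L$. A *pattern* is a triple $(h,M,\mathcal N)$ in which:

* $\mathcal N=\mathbb Z$ if $h=0$ or $h=L-1$. In this case we put $R=1$.
* Otherwise $\mathcal N=\{0,R\}+L\mathbb Z$ for some $R$ coprime to $L$. For $L=\infty$ this means $\mathcal N=\{0,R\}$ with $R=\pm1$.

The *width* and the *centres* of the pattern are
$$\ell=\frac AL,\qquad c_N=\frac{NMab}{A}-2\delta\sum_{i=1}^h((iN\gamma))\quad(N\in\mathcal N).$$
We have $L=\infty$ and $\ell=0$ exactly when $\alpha\beta$ is irrational.

**Theorem 1.** *Let $g\in\mathcal D$ and $\alpha\beta\le1$. Then $\mathcal G(g;\alpha,\beta)$ fails to be a frame if and only if at least one of the following holds.*

**(I)** *$\mu$ is concentrated on an $a$-interval.*

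**(II)** *There are a pattern with $M\ge2$ and a $\min(\ell,(M-1)w)$-interval $J$ such that $\mu$ is concentrated on $\bigcup_{N\in\mathcal N}(c_N+J)$.*

**(III)** *There are a pattern and an $\ell$-interval $J$ such that $\mu$ is concentrated on $\bigcup_{N\in\mathcal N}(c_N+J)$ and $\sum_{N\in\mathcal N}N\mu(c_N+J)=0$.*

*If $g$ is one-sided, then (III) can be omitted, and (I) says that $g(\alpha-)=0$.*

The windows of [BK], [DS] and [DZ] all lie in $\mathcal D$. For the last two, $\mu$ is a single atom or a symmetric pair of atoms. What is new is the classification for arbitrary $\mu$, together with the consequences below. The proof does not use the results of those papers.

### Consequences

A *plateau* is an open interval on which $g$ is a nonzero constant.

**Corollary 2.** *Let $0\ne g\in L^2(\mathbb R)$ vanish on $(-\infty,0)$ and be non-increasing on $(0,\infty)$.*

1. *If $g\notin L^1\cap L^\infty$, then $\mathcal F(g)=\emptyset$.*
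2. *Suppose $g\in L^1\cap L^\infty$, $\alpha\beta\le1$, and $g$ has no plateau of length $2/\beta-\alpha$. Then $(\alpha,\beta)\in\mathcal F(g)$ if and only if $g(\alpha-)>0$.*

*In particular, $\mathcal F(g)=\{\alpha\beta\le1,\ g(\alpha-)>0\}$ whenever $g$ is bounded, integrable, and strictly decreasing where it is positive.*

This contains the main theorem of [BK], and the decay assumption is optimal. It covers, for instance, $(1+y)^{-s}\mathbf 1_{[0,\infty)}(y)$ for every $s>1$.

**Corollary 3.** *For one-sided $g\in\mathcal D$ the following are equivalent.*

1. *$\mathcal F(g)=\{\alpha\beta\le1\}$.*
2. *$\mathcal F(g)$ contains the hyperbola $\alpha\beta=1$.*
3. *There are no $s>0$ and $s$-interval $J$ with $\mu(J+2s\mathbb Z)=1$.*

For example, the step function $2^{-\lfloor y^2\rfloor}\mathbf 1_{[0,\infty)}(y)$ has frame set $\{\alpha\beta\le1\}$, because the distances between its consecutive jumps tend to zero.

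**Corollary 4.** *Let $g\in\mathcal D$, let $\alpha\beta<1$ be irrational, and suppose (I) fails. Then $\mathcal G(g;\alpha,\beta)$ is a frame except in exactly the following cases:*

* *$\mu$ is concentrated on $Mb\mathbb Z$ for an integer $M\ge2$;*
* *$\mu$ is concentrated on $b\mathbb Z$ and $\int g=0$;*
* *$|g|$ is the indicator of an interval of length*
$$M(b+h\delta)+\delta\sum_{i=1}^h\Big(2\Big\lfloor\frac{iM\delta}{a-h\delta}\Big\rfloor+1\Big)$$
*for integers $M\ge2$ and $1\le h<a/\delta$.*

**Corollary 5.**

1. *Suppose $g\in\mathcal D$, $\alpha\beta<1$, and $g$ has no plateau of length $1/\beta-\alpha$. Then $\mathcal G(g;\alpha,\beta)$ is a frame unless (I) holds.*
2. *Let $\varkappa\neq0$ be a finite positive measure on $\mathbb R\setminus\{0\}$ with $\int|s|^{-1}d\varkappa(s)<\infty$, and let $F(y)=\int (y-is)^{-1}d\varkappa(s)$. Then $\mathcal F(F)\supset\{\alpha\beta<1\}$. If $\varkappa$ is concentrated on $(0,\infty)$, then $\mathcal F(F)=\{\alpha\beta\le1\}$.*

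In [BK, Corollary 1.2], $\varkappa$ had to be supported in $[s_0,\infty)$ with $s_0>0$.

### Method and credits

Like [BK], we take differences in the Ron–Shen matrix, in the spirit of the Eneström–Kakeya theorem. We take them in the other index and obtain a variance identity in place of diagonal dominance. This reduces the problem to combinatorial objects that we call chains, which we then classify.

The passage to bounded null vectors follows ideas in [S], [GRS] and [DZ]. For the indicator window, binary solutions and their relation to circle rotations were found by Dai and Sun [DS]. Our classification uses hull functions, a device from Aubry–Mather theory (see [B]).

## 2. The Ron–Shen matrices

Put
$$(G_xv)_n=\sum_{k\in\mathbb Z}g(x+bk-an)\,v_k .$$
The Ron–Shen criterion [RS] says that $\mathcal G(g;\alpha,\beta)$ is a frame if and only if there are $C_1,C_2>0$ with
$$C_1\|v\|_2\le\|G_xv\|_2\le C_2\|v\|_2\quad\text{for a.e. }x\text{ and all }v\in\ell^2(\mathbb Z).$$
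Since $g$ is real, we only consider real sequences.

For $g\in\mathcal D$, the envelope $g^*(s)=\sup_{|y|\ge s}|g(y)|$ is bounded, non-increasing and integrable on $[0,\infty)$. Hence $G_x$ is bounded on $\ell^1$, $\ell^2$ and $\ell^\infty$, uniformly in $x$. The envelope also justifies dominated convergence in the sums below.

**Lemma 6.** *Let $g\in\mathcal D$.*

(a) *If $\|G_xv\|_\infty\ge\kappa\|v\|_\infty$ for some $\kappa>0$, all $x$ and all $v\in\ell^\infty$, then $\mathcal G(g;\alpha,\beta)$ is a frame.*

(b) *Suppose $G_xv=0$ for some $x$ and some $v$ with values in $\{0,\pm1\}$. If the support of $v$ is a single point, or meets every sufficiently long interval, then $\mathcal G(g;\alpha,\beta)$ is not a frame.*

*Proof.* (a) Fix $v\in\ell^2$ and $r\ge b$. Put $y_k=x+bk$ and
$$\psi_j(y)=\max\big(0,\min(1,2-|y/r-j|)\big),$$
$$u_j=\max_{|y_k-jr|\le r}|v_k|,\qquad f_j=\max_{|an-jr|\le2r}|(G_xv)_n| .$$
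The hypothesis, applied to $(\psi_j(y_k)v_k)_k$, gives
$$\kappa u_j\le f_j+\sup_n\sum_k|g(y_k-an)|\,|\psi_j(y_k)-\psi_j(an)|\,|v_k|\le f_j+\sum_m\varepsilon_r(m)u_{j+m}.$$
Here we grouped the $k$ according to $y_k\in[(j+m)r,(j+m+1)r)$. For $|m|\le4$ we may take
$$\varepsilon_r(m)=\sup_y\sum_k|g(y+bk)|\min(1,|y+bk|/r),$$
which tends to $0$ as $r\to\infty$. For $|m|\ge5$ we have $\psi_j(y_k)=0$, so only $n$ with $|an-jr|\le2r$ contribute. We may then take $\varepsilon_r(m)=(2r/b)\,g^*((|m|-3)r)$. These terms sum to at most $(4/b)\int_r^\infty g^*$.

Choose $r$ with $\sum_m\varepsilon_r(m)\le\kappa/2$. Young's inequality gives $\|u\|_2\le(2/\kappa)\|f\|_2$. Hence $\|v\|_2\le C\|G_xv\|_2$, with $C$ independent of $x$.

(b) For finitely supported $u$, the norm $\|G_xu\|_2$ is right-continuous in $x$. So a lower frame bound would give $\|G_xu\|_2\ge C_1\|u\|_2$ for every $x$ and all such $u$. This settles the case of a single point.

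In the other case let $v^r=v\mathbf 1_{[-r,r]}$. Then $\|v^r\|_2^2\asymp r$ for large $r$, and $\|G_xv^r\|_1=O(r)$. We have $G_xv^r=-G_x(v-v^r)$. Therefore, if $an-x$ is at distance at least $s$ from $\pm br$,
$$|(G_xv^r)_n|\le\omega(s):=\sup_y\sum_{k:\,|y+bk|\ge s}|g(y+bk)| .$$
Thus $\|G_xv^r\|_2^2\le C(s+1)+C\omega(s)r$ for every $s>0$. Since $\omega(s)\to0$ as $s\to\infty$, we get $\|G_xv^r\|_2^2=o(r)$, and the lower bound fails. ∎

Let $\tilde g$ be the window given by (1) for the reflection of $\mu$ in the origin. Then $\tilde g(y)=-g((-y)-)$, so $\mathcal F(\tilde g)=\mathcal F(g)$. Conditions (I)–(III) are also invariant under this reflection: replace $J$ by $-J$ and $\mathcal N$ by $-\mathcal N$.

## 3. From null vectors to chains

For fixed $x$, and for $c\in\mathbb R$, define
$$\varphi_c(k)=\Big\lfloor\frac{x+bk-c}{a}\Big\rfloor .$$
Since $b\ge a$, the map $\varphi_c:\mathbb Z\to\mathbb Z$ is strictly increasing. Put $(\Pi_cv)_n=v_k$ if $n=\varphi_c(k)$, and $(\Pi_cv)_n=0$ if $n\notin\varphi_c(\mathbb Z)$.

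For bounded $v$, formula (1) gives
$$(G_xv)_n=\int\sum_k\big(\mathbf 1[\varphi_0(k)\ge n]-\mathbf 1[\varphi_c(k)\ge n]\big)v_k\;d\mu(c). \tag{2}$$
The inner sum has at most $|c|/b+1$ nonzero terms, so Fubini's theorem applies. Subtracting consecutive rows gives
$$(G_xv)_{n+1}-(G_xv)_n=\int(\Pi_cv)_n\,d\mu(c)-(\Pi_0v)_n. \tag{3}$$

To a strictly increasing integer sequence $(k_j)_{j\in\mathbb Z}$ we attach the possibly empty intervals
$$I_N=\{c:\ \varphi_c(k_{j+N})=\varphi_0(k_j)\text{ for all }j\},\qquad N\in\mathbb Z .$$
Clearly $0\in I_0$. If $c\in I_N$, $c'\in I_{N'}$ and $N<N'$, then $\varphi_c(k_N)=\varphi_{c'}(k_{N'})$, whence
$$c'-c>(N'-N)b-a\ge0. \tag{4}$$
So the $I_N$ are disjoint and ordered like their indices.

We call $(k_j)$ a *chain at $x$* if $\mu(\bigcup_NI_N)=1$. For a chain put
$$S=\{0\}\cup\{N:\mu(I_N)>0\},\qquad d=\gcd S,\qquad \Delta=\sum_NN\mu(I_N).$$
We call $d$ the *index* and $\Delta$ the *drift*. The series converges absolutely by (1) and (4).

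Let $E=\{k_j\}$ and $v=\mathbf 1_E$. For $c\in I_N$, the inner sum in (2) is
$$\sum_j\big(\mathbf 1[\varphi_0(k_j)\ge n]-\mathbf 1[\varphi_0(k_{j-N})\ge n]\big)=N.$$
Hence
$$(G_x\mathbf 1_E)_n=\Delta\quad\text{for all }n. \tag{5}$$

**Proposition 7.** *Suppose $\mathcal G(g;\alpha,\beta)$ is not a frame and (I) fails. Then, possibly after replacing $g$ by $\tilde g$, there is a chain with $d\ge2$, or a chain with $d=1$ and $\Delta=0$.*

*Proof.* For bounded $v$ put
$$e_n(x,v)=\int\big((\Pi_cv)_n-(\Pi_0v)_n\big)^2d\mu(c).$$

*Step 1: a limiting procedure.* Suppose we have points $x_i$, sequences $v^i$ with $\|v^i\|_\infty\le1$, and indices $m_i$ with $|v^i_{m_i}|\ge\varepsilon>0$. Shift the column index by $m_i$ and the row index by $\lfloor(x_i+bm_i)/a\rfloor$. This reduces us to $m_i=0$ and $x_i\in[0,a)$. Along a subsequence, $v^i\to v\ne0$ pointwise and $x_i\to x$, with $(x_i)$ either non-increasing or strictly increasing.

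In the first case, right-continuity and dominated convergence give
$$(G_{x_i}v^i)_n\to(G_xv)_n,\qquad e_n(x_i,v^i)\to e_n(x,v).$$
In the second case, use $g(y-)=-\tilde g(-y)$ and $\lim_{y'\uparrow y}\lfloor y'\rfloor=-1-\lfloor-y\rfloor$. The two limits are then $-(\tilde G_{-x}\tilde v)_{-n}$ and $\tilde e_{-1-n}(-x,\tilde v)$. Here $\tilde v_k=v_{-k}$, and $\tilde G,\tilde e$ are formed with $\tilde g$.

*Step 2: a null vector with $e_n=0$ for all $n$.* By Lemma 6(a), there are $x_i$ and $v^i$ with $\|v^i\|_\infty=1$ and $\|G_{x_i}v^i\|_\infty\to0$. Step 1 gives, possibly after reflection, a point $x$ and a sequence $v$ with $0<\|v\|_\infty\le1$ and $G_xv=0$.

By (3), $(\Pi_0v)_n$ is the $\mu$-mean of $(\Pi_cv)_n$, so $e_n$ is its variance. Also $(\Pi_cv)^2=\Pi_c(v^2)$, where squares are taken entrywise. Applying (3) to $v^2$ gives
$$e_n=(G_xv^2)_{n+1}-(G_xv^2)_n .$$
Since $e_n\ge0$ and $G_xv^2$ is bounded, $\sum_n e_n<\infty$.

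If $v_k\to0$ as $|k|\to\infty$, then $(G_xv^2)_n\to0$ as $|n|\to\infty$, and all $e_n$ vanish. Otherwise apply Step 1 to the fixed pair $(x,v)$, with $|m_i|\to\infty$. The shifted sequences $(e_n)$ tend to zero pointwise. In either case, possibly after reflection, we obtain $x$ and a bounded $v\ne0$ with
$$G_xv=0,\qquad \Pi_cv=\Pi_0v\ \text{ for $\mu$-a.e. }c .$$

*Step 3: the support is a chain.* Let $E=\{k:v_k\ne0\}$. For $\mu$-a.e. $c$, the map $T_c=\varphi_c^{-1}\circ\varphi_0$ is an increasing bijection of $E$, and $v\circ T_c=v$.

Suppose $T_c$ were the identity for $\mu$-a.e. $c$. Then for any $k\in E$, the $a$-interval $\{c:\varphi_c(k)=\varphi_0(k)\}$ would have full measure. This is (I), which is excluded.

So $E$ has a nontrivial increasing bijection, and is therefore unbounded in both directions. Enumerate it increasingly as $(k_j)_{j\in\mathbb Z}$. Each $T_c$ is a shift $k_j\mapsto k_{j+N}$, which means that $c\in I_N$. Thus $(k_j)$ is a chain with $d\ge1$.

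Every $N\in S$ is a period of $j\mapsto v_{k_j}$. If $d=1$, then $v$ is a nonzero multiple of $\mathbf 1_E$, and (5) gives $\Delta=0$. ∎

**Splitting a chain.** Suppose $d\ge2$. Let $I'_N$ and $I''_N$ be the intervals attached to $(k_{dj})_j$ and $(k_{dj+1})_j$. Both contain $I_{dN}$. So these two subsequences are disjoint chains of index $1$ with the same set $S$, and $\mu$ is concentrated on $\bigcup_N(I'_N\cap I''_N)$.

## 4. Classification of chains

In this section $\delta>0$. Put
$$z_j=x+\delta k_j,\qquad \Phi_c(z)=z+\delta\Big\lfloor\frac{z-c}a\Big\rfloor .$$
The function $\Phi_c$ is strictly increasing and right-continuous, and $\Phi_c(z+a)=\Phi_c(z)+b$. Since $\Phi_c(x+\delta k)=x+\delta\varphi_c(k)$, we have
$$c\in I_N\iff\Phi_c(z_{j+N})=\Phi_0(z_j)\ \text{ for all }j. \tag{6}$$

We write $[y]$ for the unit mass at $y\in\mathbb T=\mathbb R/\mathbb Z$. Congruences are modulo $1$ unless another modulus is given.

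### The models

Fix a pattern. Let $\Gamma$ be the closure of $\mathbb Z+\gamma\mathbb Z$. Thus $\Gamma=L^{-1}\mathbb Z$ if $L<\infty$, and $\Gamma=\mathbb R$ otherwise. Let $\mathfrak m$ be the Haar probability measure of $\Gamma/\mathbb Z$, and let $\lfloor y\rfloor_\Gamma$ be the largest element of $\Gamma$ not exceeding $y$. Put
$$\rho=\frac{a\gamma}\delta=M+h\gamma,\qquad U(y)=A\lfloor y\rfloor_\Gamma+\delta\sum_{i=1}^h\big(\lfloor y-iR\gamma\rfloor-\lfloor-iR\gamma\rfloor\big).$$
The function $U$ is right-continuous, non-decreasing, and strictly increasing on $\Gamma$. It satisfies $U(0)=0$ and $U(y+1)=U(y)+a$. As a measure on $\mathbb T$,
$$dU=A\mathfrak m+\delta\lambda,\qquad\lambda=\sum_{i=1}^h[iR\gamma].$$

We shall use the identity
$$([-N\gamma]-[0])*\lambda=[0]-[hN\gamma]\qquad(N\in\mathcal N). \tag{7}$$
It is trivial if $h=0$ or $N\gamma\equiv0$, and it telescopes if $N\gamma\equiv R\gamma$. If $h=L-1$, it holds because $\lambda+[0]$ is invariant under rotation by $\gamma$ and $hN\gamma\equiv-N\gamma$. This verification involves only $\gamma$, $h$, $R$ and $\mathcal N$.

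If $L<\infty$, let $t\in[0,\ell)$ and $J_t=(t-\ell,t]$. If $L=\infty$, let $t=0$ and $J_0=\{0\}$.

**Lemma 8.** *Let $N\in\mathcal N$.*

(a) *For all real $y$, $\ U(y+N\gamma)-U(y)=\delta(\lfloor y\rfloor-\lfloor y-N\rho\rfloor)$.*

(b) *We have $c\in c_N+J_t$ if and only if $\lfloor(t+U(y+N\gamma)-c)/a\rfloor=\lfloor y-N\rho\rfloor$ for all real $y$.*

(c) *For $\sigma\in\Gamma$, the sequence $z_j=t+U(\sigma+j\gamma)$ is strictly increasing, has bounded gaps, and lies in $t+A\sigma+\delta\mathbb Z$. Its intervals, given by (6), satisfy $I_N\supset c_N+J_t$.*

*Proof.* (a) Both sides are right-continuous and $1$-periodic. Their distributional derivatives agree by (7), since $N\rho\equiv hN\gamma$. Their means are $aN\gamma$ and $\delta N\rho$, which are equal.

(b) The stated identity holds exactly when
$$y_N:=N(\rho+\gamma)=NM+(h+1)N\gamma\in\Gamma$$
is the least $y$ with $t+U(y)\ge c$. The function $U$ is a step function if $L<\infty$, and is strictly increasing if $L=\infty$. So it suffices to show that $U(y_N)=c_N$ and that the jump of $U$ at $y_N$ equals $\ell$.

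We have $ay_N=NMab/A$. With $\{\cdot\}$ denoting the fractional part,
$$U(y_N)=ay_N-\delta\sum_{i=1}^h\big(\{y_N-iR\gamma\}-\{-iR\gamma\}\big).$$
We claim that the last sum equals $2\sum_{i=1}^h((iN\gamma))$. One of the following cases applies.

* If $h=0$, both sums are empty.
* If $(h+1)N\gamma\equiv0$, then $y_N\in\mathbb Z$ and the first sum vanishes. The second vanishes on pairing $i$ with $h+1-i$.
* If $N\gamma\equiv R\gamma$, then $y_N-iR\gamma\equiv(h+1-i)R\gamma$. The claim follows from $\{s\}-\{-s\}=2((s))$.

Thus $U(y_N)=c_N$. In each case $y_N\not\equiv iR\gamma$ for $1\le i\le h$, because $R\gamma$ has order $L>h$. Hence the jump at $y_N$ is $A/L=\ell$.

(c) For $y\in\Gamma$ we have $U(y)\in Ay+\delta\mathbb Z$, and $A\gamma=M\delta$. With the properties of $U$ listed above, this gives the first sentence.

Let $c\in c_N+J_t$. Use (a), together with (b) for the pairs $(N,c)$ and $(0,0)$. This gives
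$$\Phi_c(t+U(y+N\gamma))=t+U(y)+\delta\lfloor y\rfloor=\Phi_0(t+U(y)).$$
Now take $y=\sigma+j\gamma$. ∎

By (c) and (4), the sets $c_N+J_t$, $N\in\mathcal N$, are disjoint and ordered like their indices.

### Every chain of index one is a model

**Proposition 9.** *For every chain of index $1$ there are a pattern with $\mathcal N\supset S$, a number $t$ as above, and $\sigma\in\Gamma$ such that*
$$z_j=t+U(\sigma+j\gamma)\ \text{ for all but finitely many }j,\qquad I_N\subset c_N+J_t\ \text{ for }N\in S .$$
*The pattern and the function $U$ depend only on $S$ and on $\lim_{j\to\infty}z_j/j$.*

*Proof. Step 1: the hull function.* Fix integers $i,m$. By (6) and the properties of $\Phi_c$, the sign of $z_{j+i}-z_j+ma$ is unchanged when $j$ is replaced by $j+N$ with $N\in S$. Since $\gcd S=1$, this sign does not depend on $j$.

Consequently, for fixed $i$, all differences $z_{j+i}-z_j$ lie in one interval of length $a$. They are multiples of $\delta$, so they take finitely many values. Moreover $i\mapsto z_i-z_0+a$ is subadditive. So $\gamma:=\lim_{j\to\infty}z_j/(aj)$ exists, and $\gamma\ge\delta/a>0$.

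The averages of $z_{j+i}-z_j+ma$ over $1\le j\le n$ tend to $a(i\gamma+m)$. These numbers take finitely many values, all of the same sign. Hence
$$\operatorname{sgn}(z_{j+i}-z_j+ma)=\operatorname{sgn}(i\gamma+m).$$
Therefore $Z(j\gamma+m):=z_j+ma$ is well defined and strictly increasing on $\mathbb Z+\gamma\mathbb Z$. It also follows that $\gamma$ is rational exactly when two of the $z_j$ are congruent modulo $a$. This happens exactly when $\delta/a$ is rational.

Let $L$ be the order of $\gamma$ in $\mathbb T$, and define $\Gamma$ and $\mathfrak m$ as before. If $L<\infty$, put $\bar Z(y)=Z(\lfloor y\rfloor_\Gamma)$. If $L=\infty$, let $\bar Z(y)$ be the right limit of $Z$ at $y$. Put
$$\sigma=-\min\{y:\bar Z(y)\ge0\}\in\Gamma,\qquad V(y)=\bar Z(y-\sigma).$$
Then $V$ is non-decreasing and right-continuous, $V(y+1)=V(y)+a$, and $\lfloor V(y)/a\rfloor=\lfloor y\rfloor$. We have $z_j=V(\sigma+j\gamma)$ for all $j$ if $L<\infty$. If $L=\infty$, this holds whenever $V$ is continuous at $\sigma+j\gamma$.

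Let $N\in S$ and $c\in I_N$. By (6) and right-continuity,
$$\Phi_c(V(y+N\gamma))=\Phi_0(V(y))\quad\text{for all real }y.$$
Let $\xi$ be the least $y$ with $V(y+N\gamma)\ge c$. Then $\lfloor(V(y+N\gamma)-c)/a\rfloor=\lfloor y-\xi\rfloor$, so
$$V(y+N\gamma)-V(y)=\delta(\lfloor y\rfloor-\lfloor y-\xi\rfloor).$$
Integrating over a period gives $\xi=N\rho$, where $\rho:=a\gamma/\delta$. Thus
$$\Big\lfloor\frac{V(y+N\gamma)-c}a\Big\rfloor=\lfloor y-N\rho\rfloor\qquad(N\in S,\ c\in I_N). \tag{8}$$
The positive measure $\nu=dV$ on $\mathbb T$ has mass $a$, is carried by $\Gamma/\mathbb Z$, and satisfies
$$([-N\gamma]-[0])*\nu=\delta\,([0]-[N\rho])\qquad(N\in S). \tag{9}$$

*Step 2: $\rho\equiv h\gamma$ for a unique integer $0\le h<L$.* If $L<\infty$, then $L\gamma a=z_L-z_0\in\delta\mathbb Z$. So $\rho\in L^{-1}\mathbb Z=\mathbb Z+\gamma\mathbb Z$, as required.

Let $L=\infty$ and $N\in S\setminus\{0\}$. The masses $\nu_i=\nu(\{iN\gamma\})$ are non-negative and tend to $0$ as $i\to\pm\infty$. By (9),
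$$\nu_{i+1}-\nu_i=\delta\big(\mathbf 1[i=0]-\mathbf 1[iN\gamma\equiv N\rho]\big).$$
Hence $N\rho\equiv h_NN\gamma$ for a unique integer $h_N$. We have $h_N\ge0$, since otherwise $\nu_0=-\delta$.

For nonzero $N,N'\in S$ we get $(h_N-h_{N'})NN'\gamma\equiv0$. So $h_N=h$ is independent of $N$. Since $\gcd S=1$, it follows that $\rho\equiv h\gamma$.

In both cases put $A=a-h\delta$ and $M=\rho-h\gamma=\gamma A/\delta\in\mathbb Z$.

*Step 3: the set $\mathcal N$.* If $h=0$ or $h=L-1$, take $\mathcal N=\mathbb Z$ and $R=1$. Assume now that neither holds. Let $\Theta$ be the set of nonzero elements $N\gamma\in\mathbb T$ with $N\in S$. It generates the same subgroup as $\gamma$, and this subgroup is nontrivial. We show that $\Theta$ has only one element.

Suppose $\theta\ne\theta'$ lie in $\Theta$. Convolve equation (9) for $\theta$ with $[-\theta']-[0]$, and vice versa. The left sides agree, and comparing the right sides gives
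$$[-\theta']+[h\theta]+[h\theta'-\theta]=[-\theta]+[h\theta']+[h\theta-\theta'].$$
The point $-\theta'$ must occur on the right. There are two possibilities.

* If $-\theta'=h\theta-\theta'$, then $h\theta=0$. Cancelling leaves $[0]+[h\theta'-\theta]=[-\theta]+[h\theta']$, so $h\theta'=0$.
* If $-\theta'=h\theta'$, cancelling leaves $[h\theta]+[-\theta'-\theta]=[-\theta]+[h\theta-\theta']$, so $h\theta=-\theta$.

Thus $\theta$ and $\theta'$ are both annihilated by $h$, or both by $h+1$. The element $\theta\ne0$ is not annihilated by both numbers. Keeping $\theta$ fixed and varying $\theta'$, we see that one of them annihilates all of $\Theta$, and hence $\gamma$. This means $h=0$ or $h=L-1$, a contradiction.

So $\Theta=\{R\gamma\}$, where $R\gamma$ generates the same subgroup as $\gamma$. Hence $S\subset\mathcal N:=\{N:N\gamma\equiv0\text{ or }R\gamma\}$, and $\mathcal N$ has the required form.

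*Step 4: identification of $V$.* By (7) and (9), the signed measure $\nu-\delta\lambda$ is invariant under rotation by $N\gamma$ for every $N\in S$. It is therefore invariant under rotation by $\gamma$. It is carried by $\Gamma/\mathbb Z$ and has total mass $A$, so it equals $A\mathfrak m$.

If $L<\infty$, then $A/L=\nu(\{0\})>0$, because $Z$ is strictly increasing. If $L=\infty$, then $A\ge0$ because $\nu\ge0$, and $A\ne0$ because $a/\delta$ is irrational. So $A>0$, $M\ge1$ and $\gamma=M\delta/A$. Thus $(h,M,\mathcal N)$ is a pattern, and $V=t+U$ with $t=V(0)$.

We know that $V(y)\ge0$ exactly when $y\ge0$, and that the jump of $V$ at $0$ is $\ell$. Hence $0\le t<\ell$ if $L<\infty$, and $t=0$ if $L=\infty$. Now (8) and Lemma 8(b) give $I_N\subset c_N+J_t$ for $N\in S$.

If $L=\infty$, then $V$ has $h$ discontinuities modulo $1$, so $z_j=V(\sigma+j\gamma)$ with at most $h$ exceptions. Finally, $h$ and $M$ were determined by $\gamma$, while $\mathcal N$ and $R\gamma \bmod 1$ were determined by $\gamma$ and $S$. ∎

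## 5. Proof of Theorem 1

By reflection invariance, in proving sufficiency we may assume that the interval in (I), (II) or (III) is closed on the right.

If (I) holds with the interval $(t-a,t]$, take $x=t$. Then $\varphi_c(0)=\varphi_0(0)$ for $\mu$-a.e. $c$. By (2), column $0$ of $G_x$ vanishes, so the system is not a frame by Lemma 6(b).

By (5) and Lemma 6(b), the system also fails to be a frame in each of the following situations.

* **(∗)** There is a chain $E$ with bounded gaps and zero drift. Here we use $v=\mathbf 1_E$.
* **(∗∗)** There are two disjoint chains $E,E'$ at the same $x$, with bounded gaps and equal drifts. Here we use $v=\mathbf 1_E-\mathbf 1_{E'}$.

### The case $\delta=0$

Every pattern has $L=1$, $h=0$, $\ell=w=a$, $\mathcal N=\mathbb Z$ and $c_N=NMa$. Given $x$, let
$$J=\{c:\lfloor(x-c)/a\rfloor=\lfloor x/a\rfloor\}.$$
Every right-closed $a$-interval arises in this way. For $c\in Ka+J$ with $K\in\mathbb Z$, we have $\varphi_c(k)=\varphi_0(k-K)$. Hence an arithmetic progression with difference $M$ has $I_N=NMa+J$.

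Therefore (III) gives (∗) with $E=M\mathbb Z$. Likewise (II) gives (∗∗) with $E=M\mathbb Z$ and $E'=M\mathbb Z+1$.

Conversely, for any chain and any $N\in S$, the difference $k_{j+N}-k_j$ does not depend on $j$. So $k_{j+1}-k_j$ has period $N$, and a chain of index $1$ is an arithmetic progression. Now apply Proposition 7. A chain with $d=1$ and $\Delta=0$ gives (III). If $d\ge2$, then $(k_{dj})$ is a progression with difference $M\ge2$, which gives (II).

### The case $\delta>0$

If $\alpha\beta=p/q$ is rational, we dilate so that $w=1$. Then $a=p$ and $b=q$, and $\delta$ and $A$ are coprime integers. Consequently every pattern satisfies
$$\ell=\gcd(M,A),\qquad\gcd(\ell,\delta)=1,\qquad A\Gamma=\ell\mathbb Z. \tag{10}$$

**Sufficiency.** By Lemma 8(c), a pair $(t,\sigma)$ defines an increasing integer sequence $k_j=(z_j-x)/\delta$ at any $x\in t+A\sigma+\delta\mathbb Z$. It has bounded gaps. Suppose $J\subset J_t$ and $\mu$ is concentrated on $\bigcup_{N\in\mathcal N}(c_N+J)$. Then this sequence is a chain with drift $\sum_{N\in\mathcal N} N\mu(c_N+J)$. Thus (III) gives (∗).

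Under (II), we obtain (∗∗) at $x=t$ from the following pairs.

* If $\alpha\beta$ is irrational, then $t=0$. Take $(0,0)$ and $(0,\gamma/M)$, noting that $A\gamma/M=\delta$.
* If $\alpha\beta$ is rational and $M>\ell$, then $J=J_t$ for some $t$. Take $(t,0)$ and $(t,\gamma\ell/M)$. Here $\gamma\ell/M=\delta/L\in\Gamma$ and $A\gamma\ell/M=\ell\delta$.
* If $\alpha\beta$ is rational and $M=\ell\ge2$, then $J=J_t\cap J_{t+1}$ for some $0\le t<\ell-1$. Take $(t,0)$ and $(t+1,s/L)$, where $s\ell\equiv-1\pmod\delta$.

In the first two cases the chains are disjoint because $U$ is injective on $\Gamma$ and the two values of $\sigma$ differ by a number in $(0,\gamma)$. In the third case they are disjoint because distinct values of $U$ differ by at least $\ell\ge2$.

**Necessity.** Suppose the system is not a frame and (I) fails. Take a chain from Proposition 7. If $d=1$ and $\Delta=0$, then Proposition 9 and the disjointness of the sets $c_N+J_t$ give (III).

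If $d\ge2$, split the chain as at the end of Section 3. The two resulting chains have the same $S$ and the same limit of $z_j/j$. Proposition 9 gives them the same pattern and the same $U$, with parameters $(t,\sigma)$ and $(t',\sigma')$. The measure $\mu$ is concentrated on
$$\bigcup_{N\in\mathcal N}\big(c_N+(J_t\cap J_{t'})\big).$$
Since the chains are at the same $x$ and are disjoint,
$$t+A\sigma\equiv t'+A\sigma'\pmod\delta,\qquad\text{and if }t=t'\text{ then }\sigma-\sigma'\notin\gamma\mathbb Z. \tag{11}$$

Suppose $t\ne t'$. Then $\alpha\beta$ is rational. By (10) and (11), $t-t'$ is a nonzero integer, and $|t-t'|<\ell$. Hence $M\ge\ell\ge2$, and $J_t\cap J_{t'}$ has length at most $\ell-1\le\min(\ell,M-1)$. Enlarging this interval if necessary gives (II).

Suppose $t=t'$. By (11), $A(\sigma-\sigma')$ lies in $\delta\mathbb Z$ but not in $M\delta\mathbb Z$. So $M\ge2$, which gives (II) in the irrational case. In the rational case, (10) gives $A(\sigma-\sigma')\in\ell\mathbb Z\cap\delta\mathbb Z=\ell\delta\mathbb Z$. Hence $M\ne\ell$, so $\ell\le M-1$, and (II) holds with $J=J_t$.

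### One-sided windows

Let $\mu$ be concentrated on $(0,\infty)$. The sets $c_N+J$ with $N<0$ lie in $(-\infty,0)$. So (III) forces $\mu(J)=1$, which implies (I). Condition (I) is equivalent to $\mu([a,\infty))=0$, that is, to $g(\alpha-)=0$. ∎

## 6. Proofs of the corollaries

**Corollary 2(1).** Here $g\ge0$. Suppose the upper Ron–Shen bound holds. Testing it on a coordinate vector shows that $g$ is bounded.

Next take $v=\mathbf 1_{[0,2r]}$ with $r\in\mathbb N$. For a.e. $x$ and all $n$ with $0\le an-x\le br$, monotonicity gives $(G_xv)_n\ge\sum_{k=1}^rg(bk)$. There are at least $br/a-1$ such $n$, while $\|v\|_2^2=2r+1$. So these sums are bounded in $r$, and $g\in L^1$. ∎

**Corollaries 2(2) and 5(1).** If (I) holds, the system is not a frame. Suppose that (I) fails and the system is not a frame. Take a chain from Proposition 7, and an element $N\in S\setminus\{0\}$ of least modulus.

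The open interval between $I_0$ and $I_N$ is $\mu$-null, and it separates $0$ from a set of positive measure. By (4) its length is at least $|N|b-a\ge\delta$. If it is nonempty, it is a plateau by (1). This proves Corollary 5(1).

If $g$ is one-sided, all nonzero elements of $S$ have the same sign, so $\Delta\ne0$. Hence $|N|\ge d\ge2$, and the plateau has length at least $2b-a$. This proves Corollary 2(2). ∎

**Corollary 5(2).** Put
$$g(y)=\int_{s>0}e^{-2\pi sy}\,d\varkappa(s)\quad(y\ge0),\qquad g(y)=-\int_{s<0}e^{-2\pi sy}\,d\varkappa(s)\quad(y<0).$$
Then $g\in\mathcal D$ has unbounded support and no plateaus. Fubini's theorem gives $F=2\pi i\,\hat g$. The system $\mathcal G(\hat g;\alpha,\beta)$ is a frame exactly when $\mathcal G(g;\beta,\alpha)$ is. So Corollaries 5(1) and 2 apply. ∎

**Corollary 3.** Clearly (1) implies (2). Condition (II) with $a=b=s$ and $M=2$ shows that (2) implies (3).

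Suppose (1) fails. Then (I) or (II) holds for some $a\le b$. Under (I), statement (3) fails with $s=a$. Under (II), put $s=Mab/(2A)$, so that $s\ge b\ge a$.

If $h=0$ or $h=L-1$, then $c_N=2sN$ for all $N$, by the pairing $i\leftrightarrow h+1-i$. Otherwise $N\gamma$ takes only the values $0$ and $R\gamma$ modulo $1$ on $\mathcal N$. In all cases there is a number $\varepsilon$ with $|\varepsilon|\le h\delta$ such that $c_N-2sN\in\{0,\varepsilon\}$ for every $N\in\mathcal N$.

Hence $\mu$ is concentrated on $(J\cup(J+\varepsilon))+2s\mathbb Z$. The set $J$ lies in an $A$-interval, and $A+h\delta=a\le s$. So $J\cup(J+\varepsilon)$ lies in an $s$-interval, and (3) fails. ∎

**Corollary 4.** Here $J=\{0\}$. For $h=0$ we have $c_N=NMb$, so (II) and (III) give the first two cases, by (1).

For $h\ge1$ we have $\mathcal N=\{0,R\}$ with $R=\pm1$. Since $\mu(\{0\})=0$, the measure $\mu$ must be the unit mass at $\pm c_1$. Then (III) is impossible, and (II) requires exactly $M\ge2$. The stated formula for $c_1$ follows from $2((i\gamma))=2i\gamma-2\lfloor i\gamma\rfloor-1$ and the identity $ab-h(h+1)\delta^2=A(b+h\delta)$. ∎
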